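\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{informaltheorem}[theorem]{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\depth}{depth}

\title{Incremental Minimum-Cost Flow, SCCs and Topological Order\\
in $m\cdot 2^{O(\sqrt{\log m\log\log m})}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve thresholded minimum-cost flow on a directed graph undergoing $m$ edge insertions deterministically in total time $m\cdot 2^{O(\sqrt{\log m\log\log m})}$. The first almost-linear time algorithm, by Chen-Kyng-Liu-Meierhans-Probst Gutenberg (STOC 2024), has overhead $e^{O(\log^{167/168}m\log\log m)}$, and the exponent was recently lowered to $20/21$. Our bound is also new for static minimum-cost flow, where the best exponents were $3/4$ with randomization and $5/6$ without. In the same time we maintain the strongly connected components of an incremental graph together with a topological order of them, which is accessed through queries of subpolynomial cost.

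These results come from a new dynamic min-ratio cycle data structure: a single hierarchy of sparsifiers that loses only a polylogarithmic factor per level. A deletion at one level may cause many insertions at the next, but an insertion never causes a deletion, so the large factor is paid once. Spanners are replaced by \emph{ranked spanners}, whose paths may be long provided that most of their edges come from small sets that skip several levels. When the data structure finds no good cycle, it gives query access to vertex potentials certifying that there is none.
\end{abstract}

\tableofcontents

\section{Introduction}

A dynamic graph algorithm keeps the solution to a problem up to date while the graph changes. We study \emph{incremental} directed graphs, which grow by one edge at a time. Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKL24} obtained total update time $m^{1+o(1)}$ for cycle detection, strongly connected components (SCCs), and approximate $s$-$t$ distances and flows in such graphs. The problem behind these results is the following one from \cite{BLS23}.

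\begin{definition}[Incremental thresholded min-cost flow]
We are given vertex demands, a threshold $F$, and a directed graph whose edges arrive one by one, each with a capacity and a cost. After each arrival we must say whether some feasible flow routes the demands at cost at most $F$.
\end{definition}

The known $m^{o(1)}$ factors are very large, because the algorithms nest several recursive data structures inside one another. We show that one recursion suffices. Throughout, $\gamma$ denotes a quantity of the form
\[
\gamma = 2^{O(\sqrt{\log m\log\log m})}.
\]

\begin{informaltheorem}
For polynomially bounded integer inputs, incremental thresholded min-cost flow can be solved deterministically in total time $m\gamma$.
\end{informaltheorem}

The $\ell_1$ interior point method (IPM) of \cite{CKL22} reduces min-cost flow to a sequence of approximate \emph{min-ratio cycle} problems. Each asks for a cycle whose gradient is as negative as possible relative to its length. The data structures of \cite{CKL22,BCK23} handle only the update sequences of the static IPM. The one of \cite{CKL24} handles all sequences, which by \cite{BLS23} solves the incremental problem. Kyng, Meierhans, Probst Gutenberg and Sulser \cite{KMPS26} simplified and accelerated it by extracting cycles directly from the distance oracle of \cite{KMP24}. The fastest static algorithms use cuts in place of cycles \cite{BCK24}. The table lists the running times in the form $m\cdot e^{O(x)}$.

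\begin{center}
\begin{tabular}{llll}
Reference & Setting & Type & $x$\\ \hline
\cite{CKL22} & static & randomized & $\log^{7/8}m\log\log m$\\
\cite{BCK23} & static & deterministic & $\log^{17/18}m\log\log m$\\
\cite{BCK24} & static, decremental & randomized & $\log^{3/4}m\log\log m$\\
\cite{BCK24} & static, decremental & deterministic & $\log^{5/6}m\log\log m$\\
\cite{CKL24} & static, incremental & deterministic & $\log^{167/168}m\log\log m$\\
\cite{KMPS26} & static, incremental & deterministic & $\log^{20/21}m\log\log m$\\
This paper & static, incremental & deterministic & $\sqrt{\log m\log\log m}$
\end{tabular}
\end{center}

We do not reach time $m\log^{O(1)}m$, which remains open even for static maximum flow. Our overhead is the minimum of $m^{\Theta(1/d)}\log^{\Theta(d)}m$ over the depth $d$, so a hierarchy that loses a logarithmic factor per level cannot improve it by a different choice of parameters.

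\subsection{Paper Organization}

Section~\ref{sec:app} states our results and Section~\ref{sec:over} explains the ideas. After the preliminaries in Section~\ref{sec:prelim}, Section~\ref{sec:mrc} assembles the min-ratio cycle data structure from the guarantees of one level. Section~\ref{sec:level} constructs a level, using the ranked spanners of Section~\ref{sec:spanner}. Section~\ref{sec:ipm} contains the IPM and the algorithm for SCCs and topological order.

\subsection{Applications}\label{sec:app}

In all statements, $m$ bounds both the number of vertices and the number of edges.

\paragraph{Application \#1: Incremental and static min-cost flow.}

\begin{theorem}[Incremental thresholded min-cost flow]\label{thm:main}
Suppose the demands, capacities and costs are integers of absolute value $m^{O(1)}$, and $F$ is an integer. A deterministic algorithm identifies the first insertion after which a feasible flow of cost at most $F$ exists, and then outputs such a flow. Its total running time is $m\gamma$.
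\end{theorem}

Binary search on $F$ gives exact static min-cost flow and maximum flow in deterministic time $m\gamma$. For positive costs, running one copy for each threshold $\lfloor(1+\eps)^i\rfloor$, as in \cite{CKL24}, maintains a $(1+\eps)$-approximate min-cost flow or $s$-$t$ shortest path in total time $m\gamma/\eps$.

\paragraph{Application \#2: Cycle detection, SCCs and topological order.}
Maintaining a topological order in almost-linear time was left open in \cite{CKL24}. The best bounds we know of are $\Ot(m^{4/3})$ \cite{BK20} and $O(n^2\log n)$ for $n$ vertices \cite{BFGT16}. Those algorithms store the order explicitly, whereas ours computes the label of a vertex on demand.

\begin{theorem}[Incremental SCCs and topological order]\label{thm:scc}
A deterministic algorithm explicitly maintains the SCCs of an incremental directed graph in total time $m\gamma$. After every insertion it also defines distinct labels for the SCCs that increase along every edge between two SCCs. The label of any SCC can be computed in worst-case time $\gamma$.
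\end{theorem}

\paragraph{Application \#3: Fully dynamic distances.}

\begin{theorem}[Distance oracle]\label{thm:apsp}
Consider an initially empty undirected graph with integer lengths in $[1,m^{O(1)}]$. A deterministic data structure processes $N$ edge insertions, edge deletions and $\gamma$-approximate distance queries in time $(m+N)\gamma$.
\end{theorem}

For comparison, \cite{KMP24} has stretch $e^{O(\log^{6/7}m\log\log m)}$ and update time $e^{O(\log^{20/21}m\log\log m)}$. Its bounds are worst-case, and its queries are faster than ours.

\subsection{Overview}\label{sec:over}

We maintain graphs $G_0,G_1,\dots,G_d$, each smaller than the last by a factor $k$. A loss incurred at every level is raised to the power $d$, so it must be polylogarithmic. A loss incurred once may be as large as $k^{O(1)}$.

As in \cite{KMP24}, which builds on \cite{TZ05,ASZ20}, a level computes a small ball around each vertex, and $O(\log m)$ forests with small trees such that every short path has low stretch in some forest. As in \cite{KMPS26}, it looks for good cycles inside balls and trees. It then contracts the trees and sparsifies the edges. Those papers use a dynamic spanner for the last step, and its stretch and recourse are $m^{o(1)}$ \emph{per level}. We avoid this loss as follows.

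\paragraph{Triangular recourse.}
When an edge is deleted, we abandon all balls and trees near it and pass their $k^{O(1)}$ edges to the next level unchanged. Insertions are handled without deleting anything. The numbers of deletions and insertions therefore evolve by a matrix
$\bigl(\begin{smallmatrix}a&0\\ b&a\end{smallmatrix}\bigr)$
with $a=\log^{O(1)}m$ and $b=k^{O(1)}$. Its $d$-th power contains $b$ only to the first power.

\paragraph{Ranked spanners.}
We do not know how to maintain a spanner of polylogarithmic stretch deterministically within our time bound. We maintain edge sets $S_0,S_1,\dots$ whose sizes drop by about a factor $k$ each, such that every edge is spanned by a walk with $\log^{O(j+1)}m$ edges from $S_j$. The set $S_j$ is small enough to skip $j$ levels of the hierarchy. It escapes the distortion of those levels, and this pays for the length of the walk.

\paragraph{Gradients by bucketing.}
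We admit edges one at a time, and only when the graph is certified to have no very good cycle. So whenever a level is built, gradients are bounded by lengths, up to a change of potential. We can then split the edges into $\Ot(k)$ buckets inside which all short cycles have negligible gradient. Each bucket is sparsified without regard to gradients.

\paragraph{Potentials.}
We prove correctness by extending vertex potentials from $G_{i+1}$ to $G_i$, in the manner of Whitney-type Lipschitz extensions (see \cite{LN05}). Each extended value depends on polylogarithmically many values at the next level, so potentials can be queried. For a suitable objective they form a topological order.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
We assume that $m$ exceeds a large constant, and $\Ot(\cdot)$ hides factors $\log^{O(1)}m$. All graphs have size $m^{O(1)}$. Stored numbers have absolute value $m^{O(1)}$ and $O(\log m)$ fractional bits. For a large constant $c_0$ we set
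\[
d_0=\Bigl\lceil\sqrt{\log m/\log\log m}\,\Bigr\rceil,\qquad
k=2^{\lceil c_0d_0\log\log m\rceil},\qquad
d=\lceil\log_k m\rceil\le d_0,\qquad \Delta=k^4 .
\]
Thus $k\le m$ and $k^{O(1)}=\gamma$. The symbol $\Gamma$ denotes a quantity $\log^{O(d_0)}m$ that may change from line to line. The constants hidden in $\Ot(\cdot)$ and $\Gamma$ never depend on $c_0$, so we choose $c_0$ such that $\Gamma\le k/4$ at every occurrence.

\paragraph{Walks and potentials.}
Until Section~\ref{sec:ipm}, graphs are undirected and may have loops and parallel edges. An edge has a length $\ell(e)>0$ and a gradient $g(e)$, and the gradient changes sign when the edge is traversed backwards. Both extend additively to walks. For $\phi:V\to\mathbb R$ and a walk $P$ from $u$ to $v$, let
\[
\err_\phi(P)=g(P)-(\phi(v)-\phi(u)).
\]
We call $\phi$ an \emph{$\eps$-potential} if $|\err_\phi(e)|\le\eps\ell(e)$ for all edges $e$. A closed walk $P$ is \emph{$\eps$-improving} if $g(P)<-\eps\ell(P)$. Bellman--Ford with weights $g+\eps\ell$ on both orientations of all edges finds either an $\eps$-improving cycle or an $\eps$-potential.

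\paragraph{Tools.}
We use four known algorithms, all deterministic. Below, $M$ is the size of the graph.

\begin{theorem}[Low-stretch trees \cite{EEST08}]\label{thm:lsst}
Given a connected multigraph with lengths $\ell$ and weights $w\ge0$, one can compute in time $\Ot(M)$ a spanning tree $T$ with $\sum_{e=uv}w_e\dist_T(u,v)\le\Ot(1)\sum_ew_e\ell(e)$.
\end{theorem}

The cited statement is the case $w_e=1/\ell(e)$. The general case follows by replacing $e$ with $1+\lfloor Mw_e\ell(e)/\sum_{e'}w_{e'}\ell(e')\rfloor$ parallel copies.

\begin{theorem}[Sparse covers \cite{ABCP98}]\label{thm:cover}
There is $\kappa=\Ot(1)$ such that, for any $s>0$, one can compute in time $\Ot(M)$ vertex sets (\emph{clusters}) of diameter at most $\kappa s$, such that every ball of radius $s$ lies in some cluster and every vertex lies in at most $\kappa$ clusters.
\end{theorem}

\begin{theorem}[Even--Shiloach trees \cite{ES81}]\label{thm:es}
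In an unweighted graph undergoing deletions, distances and shortest paths from a shrinking source set can be maintained up to depth $h$ in total time $O(Mh)$.
\end{theorem}

\begin{theorem}[Flow rounding \cite{KP15}]\label{thm:round}
Given linear costs and a flow routing integer demands, one can round every edge value up or down in time $\Ot(M)$, preserving the demands and not increasing the cost.
\end{theorem}

\section{Dynamic Min-Ratio Cycle}\label{sec:mrc}

Our main technical result is the following data structure.

\begin{theorem}[Cycle or potential]\label{thm:ds}
Let $G$ be an initially empty graph undergoing edge insertions and deletions, with at most $m$ vertices and $m$ edges at any time. An edge is inserted with a length, a gradient, a cost $c(e)$ and a flow value $f_e$. There is a deterministic data structure that after every update is in one of two states.
\begin{itemize}
\item \underline{Settled:} it defines a $\frac18$-potential of $G$, which can be evaluated at any vertex in worst-case time $k^{O(1)}$.
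\item \underline{Active:} it implicitly holds a $\frac1k$-improving closed walk $P$. The operation $\textsc{Push}$ adds $\alpha$ units of flow along $P$ to $f$, where $k^{-3}/2\le\alpha\ell(P)\le k^{-3}$, and returns the change in cost.
\end{itemize}
Deleting $e$ returns $f_e$. The data structure explicitly maintains estimates $x_e$, equal to $f_e$ at insertion, with $\ell(e)|f_e-x_e|\le k^{-2}$. The total variation of all values $\ell(e)x_e$ is at most $k^{-3}$ times the number of pushes. Any $N$ updates and pushes take time $(m+N)k^{O(1)}$.
\end{theorem}

\begin{remark}
Running $O(\log m)$ copies with gradients scaled by powers of two gives a $k$-approximate dynamic min-ratio cycle data structure: use the active copy with the smallest scaling.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:apsp}]
Give all edges gradient $0$. To query $u\ne v$, for $r=1,2,4,\dots,m^{O(1)}$ insert an edge $uv$ with length $1$ and gradient $r$, read the state, and delete the edge. If the state is settled, then $r-\frac18\le\frac18\dist(u,v)$. If it is active, then $P$ crosses the new edge a net number $q\ne0$ of times, so $|q|\dist(u,v)\le\ell(P)<k|q|r$. Hence the first active $r$ satisfies $r\le\dist(u,v)\le kr$. If there is none, $u$ and $v$ are disconnected.
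\end{proof}

\paragraph{Links and pins.}
Let $m_i=k^{d+1-i}$, so that $m\le m_0\le k^2m$ and $m_d=k$. Let $\eps_i=\Lambda^{-i}/8$, where $\Lambda=\Ot(1)$ is a power of two fixed in Section~\ref{sec:extend}. Then $\eps_d\ge1/\Gamma\ge1/k$.

We maintain graphs $G_0,\dots,G_d$ on the vertex set of $G$, storing only their edges, which we call \emph{links}. For $i<d$, \emph{level $i$} receives $G_i$ and maintains $G_{i+1}$. A link of $G_{i+1}$ is either a link of $G_i$, which we say is \emph{released}, or a \emph{segment}. A segment is a new link that stands for a walk in the current $G_i$ and has the same endpoints, length, gradient and cost. Thus every link represents a walk in $G_0$.

A link may carry \emph{pins}, each with a height $p\le d$. A pin forces the link to be passed on unchanged until it reaches $G_p$. Pins vanish when their link is deleted.

\begin{definition}[Valid potential]
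A function $\phi$ is \emph{$i$-valid} if it is an $\eps_i$-potential of $G_i$, and $|\err_\phi(e)|\le\eps_p\ell(e)$ for every link $e$ of $G_i$ with a pin of height $p>i$.
\end{definition}

We prove the next lemma in Section~\ref{sec:level}.

\begin{lemma}[One level]\label{lem:level}
Suppose that, when level $i$ is built, $G_i$ has at most $m_i$ links, and the \emph{base graph} formed by its links without a pin of height $>i$ has a $1$-potential. Then $G_{i+1}$ can be maintained deterministically under insertions, deletions and changes of pins in $G_i$ with the following guarantees.
\begin{enumerate}
\item\label{L:struct} \underline{Structure:} Every link of $G_i$ with a pin of height $>i$ is released. A segment consists of $k^{O(1)}$ distinct links of the base graph, and each link lies on $\Ot(1)$ segments.
\item\label{L:pins} \underline{Pins:} The level places pins of heights $i+1+j\le d$, with $j\ge0$, on links of $G_{i+1}$. It holds at most $\Gamma km_i/(\Delta k^j)$ pins of height $i+1+j$ at any time, and places at most $\Gamma k^2m_i/\Delta$ pins in total.
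\item\label{L:size} \underline{Size:} Right after the build, $G_{i+1}$ has $\Ot(m_i/\Delta+q)$ links, where $q$ is the number of pins of height $>i$ then in place.
\item\label{L:rec} \underline{Recourse:} An insertion into $G_i$ or a new pin causes $\Ot(1)$ insertions into $G_{i+1}$ and no deletion. A deletion causes $\Ot(1)$ deletions and, apart from those due to new pins, $k^{O(1)}$ insertions. Removing a pin causes no change.
\item\label{L:pot} \underline{Cycle or potential:} The level keeps a list of $\eps_d$-improving closed walks in $G_i$, each with $k^{O(1)}$ links. If the list is empty, every $(i+1)$-valid $\phi'$ yields an $i$-valid $\phi$. One value of $\phi$ can be computed from $\Ot(1)$ values of $\phi'$ in time $k^{O(1)}$.
\item\label{L:time} \underline{Time:} Building the level and processing $N$ changes takes time $(m_i+N)k^{O(1)}$.
\end{enumerate}
\end{lemma}

\paragraph{Algorithm.}
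An update to $G_0$ is processed by levels $0,1,\dots,d-1$ in turn, each passing its batch of changes to the next. Suppose $G_{i+1}$ has more than $m_{i+1}$ links once level $i$ has finished. Then we instead discard levels $i,\dots,d-1$ and the pins they placed, and build them again in this order. Finally we run Bellman--Ford on $G_d$. It returns an $\eps_d$-improving cycle, which we regard as the list of level $d$, or a $d$-valid function.

Edges inserted into $G$ first enter a queue. A deleted edge is removed from the queue or from $G_0$. After each update to $G$, we repeat the following \emph{admission step} while all lists are empty and the queue is not: remove the pin placed by the previous admission step, and move one edge from the queue to $G_0$ with a pin of height $d$. At the end we are active if some list is nonempty, and settled otherwise.

\begin{claim}[Correctness]\label{clm:correct}
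Every build satisfies the hypotheses of Lemma~\ref{lem:level} and leaves at most $m_{i+1}/2$ links in $G_{i+1}$. If all lists are empty, then $G_0$ has a $\frac18$-potential that can be evaluated in time $k^{O(1)}$.
\end{claim}
\begin{proof}
We use induction over time. The last statement follows by applying item~\ref{L:pot} for $i=d-1,\dots,0$. An evaluation makes $\Ot(1)^d\le\Gamma$ recursive calls.

Admission steps occur only when all lists are empty. So $G_0$ without the last admitted edge $e^*$ always has a $\frac18$-potential. The edge $e^*$ has been pinned since its arrival, so it lies in no base graph and hence on no segment. All other links thus represent walks avoiding $e^*$, and this potential is a $1$-potential of any new base graph.

By the rebuilding rule, $G_i$ has at most $m_i$ links when level $i$ is built. A pin of height $i'+1+j>i$ placed by a level $i'\le i$ has $m_{i'}/k^j\le m_i$. By items~\ref{L:pins} and~\ref{L:size}, the new $G_{i+1}$ has at most $\Gamma(km_i/\Delta+1)\le m_{i+1}/2$ links.
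\end{proof}

\begin{claim}[Update time]
Any $N$ updates take time $(m+N)k^{O(1)}$.
\end{claim}
\begin{proof}
Let $b_i$ be the number of builds of level $i$, and $Y=\max_ib_im_i$. Let $I_i$ and $D_i$ count the insertions and deletions in $G_i$, excluding its replacement during a build of level $i-1$. Then $I_0,D_0\le N$. By item~\ref{L:pins}, the number of pins ever placed is $Q\le N+\Gamma k^2Y/\Delta$. By item~\ref{L:rec},
\[
D_{i+1}\le\Ot(1)D_i,\qquad I_{i+1}\le\Ot(1)(I_i+Q)+k^{O(1)}D_i .
\]
Hence $D_i\le\Gamma N$ and $I_i\le k^{O(1)}N+\Gamma k^2Y/\Delta$ for all $i$. By Claim~\ref{clm:correct}, $G_{j+1}$ overflows at most $2I_{j+1}/m_{j+1}$ times. Therefore
\[
b_im_i\le m_0+\sum_{j\le i}\frac{2I_{j+1}m_i}{m_{j+1}}\le m_0+4k\max_jI_j\le m_0+k^{O(1)}N+\frac{\Gamma k^3}{\Delta}Y .
\]
The last term is at most $Y/4$. So $Y$, $Q$, $I_i$ and $D_i$ are all at most $(m+N)k^{O(1)}$, and item~\ref{L:time} gives the claim.
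\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
It remains to maintain the flow. Every segment $o$ has a counter $x_o$, initially $0$, and the counter of an edge of $G$ is its estimate. We represent $f$ as the sum, over edges and segments $o$, of $x_o$ units of flow along the walk that $o$ represents. \textsc{Push} picks a suitable power of two $\alpha$ and adds $\pm\alpha$ to the counters on one listed walk. To \emph{flush} a segment, add its counter with the proper signs to those of its constituent links, and reset it. This does not change $f$. At the end of each operation we flush, from high levels to low ones, all segments that were removed and all segments with $\ell(o)|x_o|>k^{-3}$.

Call $\ell(o)|x_o|$ the \emph{mass} of $o$. A push creates mass at most $k^{-3}$. A flush moves mass to links created at lower levels without increasing it, since lengths add along walks. This proves the bound on the total variation. It also shows that there are at most $d$ threshold flushes per push on average. A flush takes time $k^{O(1)}$.

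By item~\ref{L:struct}, an edge $e$ occurs at most $\Gamma\le k$ times in total on the walks of all segments, and each of these segments has length at least $\ell(e)$. Thus $\ell(e)|f_e-x_e|\le k^{-2}$. Once $e$ is deleted no segment contains it, so $x_e=f_e$.
\end{proof}

\section{A Sparsifier with Triangular Recourse}\label{sec:level}

In this section we prove Lemma~\ref{lem:level}. We rely on the following theorem, proved in Section~\ref{sec:spanner}.

\begin{theorem}[Ranked spanner]\label{thm:spanner}
There is $\lambda=\Ot(1)$ with the following property. Let $H$ be an unweighted loopless multigraph with $n$ vertices and maximum degree $D$ undergoing vertex deletions, and let $r=\lfloor\log_kn\rfloor$. One can deterministically maintain $S_0,\dots,S_r\subseteq E(H)$ such that:
\begin{enumerate}
\item the endpoints of every edge of $H$ are joined by a walk whose steps can be assigned ranks so that, for each $j$, at most $\lambda^{j+1}$ steps have rank $j$ and all of them use edges of $S_j$;
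\item $|S_j|\le\lambda^{j+1}n/k^j$ at all times, and $S_j$ undergoes at most $k\lambda^{j+1}n$ insertions in total.
\end{enumerate}
The total time is $O(kD\lambda^{r+1}n)$.
\end{theorem}

\subsection{Building a Level}

\paragraph{Degrees.}
Let $B$ be the base graph without isolated vertices. Split each vertex $v$ of degree above $\Delta$ into $\lceil\deg(v)/\Delta\rceil$ \emph{copies} of degree at most $\Delta$. There are $O(m_i/\Delta)$ copies, and $|V(B)|\le2m_i$. In $G_{i+1}$ a copy stands for its original vertex. From now on $B$ is fixed: a deleted edge is only marked as deleted, and $\dist$ refers to $B$ as built. A component of $B$ is \emph{large} if it has at least $\Delta$ vertices, and \emph{small} otherwise.

\paragraph{Balls.}
For each vertex in a large component, compute a set of its $\Delta$ nearest vertices. Let $A$ consist of a greedy hitting set for these sets and of all vertices lying in more than $\Delta^2$ of them. Then $|A|=\Ot(m_i/\Delta)$. For $x$ in a large component, $\Ball(x)$ consists of all $y$ with $\dist(x,y)<\dist(x,A)$, together with one nearest vertex of $A$. For $x$ in a small component, $\Ball(x)$ is that component.

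A ball has at most $\Delta$ vertices. A vertex outside $A$ lies in at most $\Delta^2$ balls. A vertex of $A$ lies in at most $\Delta^3+1$ balls, because each of them other than its own contains one of its neighbors outside $A$.

For $y\in\Ball(x)$ fix a shortest path $\pi(x,y)$; it stays in $\Ball(x)$. A \emph{short path} is such a path, its reverse, or a single edge. Let $\mathcal P$ be the set of walks formed by concatenating at most three short paths. It has $m_ik^{O(1)}$ members, each with $k^{O(1)}$ edges.

\paragraph{Forests.}
Let $T$ consist of one spanning tree for each component of $B$, and let $F\subseteq T$ be a rooted spanning forest. We call the trees of $F$ \emph{pieces}, and write $\depth(u)$ for the length of the path from $u$ to its root. An edge $e=uv$ is \emph{crossing} if it joins two pieces. Define
\[
\ell_F(e)=\ell(e)+\dist_T(u,v)+
\begin{cases}\depth(u)+\depth(v)&\text{if $e$ is crossing,}\\0&\text{otherwise.}\end{cases}
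\]
The next lemma follows \cite{CKL22,KMP24}.

\begin{lemma}[Forests]\label{lem:forests}
In time $m_ik^{O(1)}$ we can compute $O(\log m)$ pairs $(T,F)$ such that every $P\in\mathcal P$ has $\ell_F(P)\le\Ot(1)\ell(P)$ for some pair. In each $F$, every piece has at most $\Delta^2$ vertices, each small component is one piece, and the large components contain at most $4m_i/\Delta$ pieces.
\end{lemma}
\begin{proof}
Given weights $w\ge0$, take $T$ from Theorem~\ref{thm:lsst} and root its trees arbitrarily. Going bottom-up, mark a vertex if its subtree has at least $\Delta$ vertices outside the subtrees of earlier marks. Close the marks under lowest common ancestors, which at most doubles their number. These are the roots in the large components. The paths of $T$ that join two roots and have no root in their interior are edge-disjoint.

The \emph{load} of a tree edge is the total weight of the edges $uv$ with that edge on $T[u,v]$. From each root-to-root path $Q$ as above, remove an edge $e_Q$ of minimum load. This gives $F$. Each piece has one root, and removing it leaves at most $\Delta$ trees with fewer than $\Delta$ vertices each.

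If $uv$ is crossing, then $T[u,v]$ leaves the piece of $u$ through some $e_Q$, and one end of $Q$ is the root of $u$. So $\depth(u)\le\dist_T(u,v)+\ell(Q)$, and likewise for $v$. By the choice of $e_Q$,
\[
\sum_Q\mathrm{load}(e_Q)\ell(Q)\le\sum_{e'\in T}\mathrm{load}(e')\ell(e')=\sum_{e=uv}w_e\dist_T(u,v).
\]
Hence $\sum_ew_e\ell_F(e)\le\Ot(1)\sum_ew_e\ell(e)$.

Now let each walk $P\in\mathcal P$ that is not yet served add $1/\ell(P)$, rounded to a power of two, to $w_e$ for every occurrence of $e$ in $P$. By Markov's inequality, the resulting pair serves half of these walks. Repeat $O(\log m)$ times.
\end{proof}

\paragraph{Segments.}
Decompose each piece of each $F$ into heavy paths, and number the vertices of each heavy path $0,1,\dots$ from the top. The possible segments are the light edges and the subpaths with index range $[a2^s,(a+1)2^s]$ for integers $a,s\ge0$. An edge lies on $O(\log m)$ of them per forest.

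For a vertex $v$, let $\Sigma_F(v)$ contain the light edges on the path from $v$ to its root. For each heavy path that this path meets, with deepest index $z$, and for each $s$, it also contains the segments with $2^s$ edges inside $[z-2^{s+1},z+2^{s+1}]$. Then $|\Sigma_F(v)|=O(\log^2m)$. A maximal dyadic subinterval of length $2^s$ of an interval $[z,z']$ lies within distance $2^{s+1}$ of $z$ or of $z'$, and of $z'$ if $z=0$. Therefore $F[u,v]$ is a concatenation of segments from $\Sigma_F(u)\cup\Sigma_F(v)$, and the path from $v$ to its root is a concatenation of segments from $\Sigma_F(v)$.

\paragraph{Buckets.}
Fix a pair $(T,F)$. For a crossing edge $e=uv$, let $\hat e$ be the walk from the root of $u$ through $e$ to the root of $v$. Note that $\ell(\hat e)\le\ell_F(e)$.

\begin{lemma}[Buckets]\label{lem:buckets}
The crossing edges can be partitioned into $\Ot(k)$ buckets, each with an integer $s$, such that $2^{s-1}<\ell_F(e)\le2^s$ for all $e$ in the bucket. Moreover, every closed walk made of $p$ walks $\hat e$ from one bucket, in either direction, has gradient at most $p2^s/k$ in absolute value.
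\end{lemma}
\begin{proof}
Let $\psi_T$ have zero error on all edges of $T$. Then $\err_{\psi_T}(\hat e)=\err_{\psi_T}(e)$ is the gradient of the cycle that $e$ forms with $T$. Since $B$ has a $1$-potential, its absolute value is at most $\ell_F(e)$.

Number the pieces in binary. For each crossing edge $e$, choose a position $a$ where the numbers of its two pieces differ, and orient $e$ from bit $0$ to bit $1$. Put $e$ in bucket $(a,s,q)$, where $s=\lceil\log_2\ell_F(e)\rceil$ and $q=\lfloor k\err_{\psi_T}(e)/2^s\rfloor\in[-k,k]$. For one bucket, obtain $\psi$ from $\psi_T$ by adding $q2^s/k$ on all pieces whose bit $a$ is $1$. Then $|\err_\psi(\hat e)|\le2^s/k$ throughout the bucket. The gradient of a closed walk is the sum of these errors.
\end{proof}

For each forest and each nonempty bucket, we run Theorem~\ref{thm:spanner} on the graph whose vertices are the pieces in large components and whose edges are those of the bucket. It has $n\le4m_i/\Delta\le k^{d-i-1}$ vertices and degree at most $\Delta^3$. In particular, all ranks $j$ satisfy $i+1+j\le d$.

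\paragraph{Cells.}
A \emph{cell} is a ball or the vertex set of a piece. Cells have size $k^{O(1)}$, and each vertex lies in $k^{O(1)}$ cells. On the subgraph induced by each cell we run Bellman--Ford and store an $\eps_d$-improving cycle or an $\eps_d$-potential. Cells are initially \emph{intact} and may later \emph{break}. The list of the level consists of the cycles stored at intact cells.

Finally, we compute a sparse cover of $B$ (Theorem~\ref{thm:cover}) for each of the $O(\log m)$ powers of two between $\min_e\ell(e)/(8\kappa)$ and $\sum_e\ell(e)$. For each cluster $X$ of scale $s$ we fix a vertex $c_X\in X$ and put $r_X=\kappa s$.

\subsection{Handling Updates}

We keep a growing set of \emph{terminals} in $V(B)$. It initially contains the copies, the set $A$, and the roots in large components. Whenever a link is released, its endpoints in $B$ become terminals. The graph $G_{i+1}$ consists of the undeleted released links and, for every forest $F$ and terminal $v$, the segments of $\Sigma_F(v)$ that contain no deleted edge. The rules are as follows.
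\begin{itemize}
\item A link of $G_i$ is released if it is not in $B$, or as soon as it has a pin of height $>i$. It stays released until it is deleted.
\item When an edge of $B$ is deleted, every cell containing one of its endpoints breaks. All vertices of a broken cell become terminals, and all undeleted edges of $B$ incident to them are released. A broken piece is deleted from the ranked spanners of its forest.
\item While an edge $e$ is in a set $S_j$ of a ranked spanner, we keep pins of height $i+1+j$ on $e$ and on the $\Ot(1)$ segments that form the rest of $\hat e$. These segments are in $G_{i+1}$, because $e$ is released and both of its pieces are intact.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:level}, except item~\ref{L:pot}]
Item~\ref{L:struct} holds by construction. Item~\ref{L:pins} follows by summing Theorem~\ref{thm:spanner} over $\Ot(k)$ buckets, using $\lambda^{d}\le\Gamma$. Releasing a link or adding a terminal inserts $\Ot(1)$ links into $G_{i+1}$ and deletes none. At the build there are $\Ot(m_i/\Delta)$ initial terminals and only pinned links are released, which gives item~\ref{L:size}. Deleting a link removes from $G_{i+1}$ only that link and the $\Ot(1)$ segments containing it, and it breaks $k^{O(1)}$ cells. This gives item~\ref{L:rec}. The build takes time $m_ik^{O(1)}$, and so does all work of the ranked spanners. Everything else takes time $k^{O(1)}$ per change, which gives item~\ref{L:time}.
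\end{proof}

\subsection{Extending Potentials}\label{sec:extend}

We now prove item~\ref{L:pot}. No deleted edge touches an intact cell, so the listed cycles are closed walks in the current $G_i$. Assume that the list is empty and that $\phi'$ is $(i+1)$-valid. Then every intact cell stores an $\eps_d$-potential. We require $\Lambda\ge2\lambda$.

\begin{lemma}[Walks between terminals]\label{lem:terminal}
There is $L$ with $\eps_{i+1}\le L\le\Ot(1)\eps_{i+1}$, where the factor does not depend on $\Lambda$, such that $|\err_{\phi'}(P)|\le L\ell(P)$ for every $P\in\mathcal P$ that joins terminals and has no deleted edge.
\end{lemma}
\begin{proof}
Take the forest $F$ that Lemma~\ref{lem:forests} provides for $P$. We define $\phi_F$ on $V(B)$ so that it equals $\phi'$ on terminals and is an $\eps_{i+1}$-potential of each intact piece, viewed as a tree. Broken pieces consist of terminals. On a piece without terminals take $\psi_T$. On any other piece take
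\[
\phi_F(x)=\min_t\bigl\{\phi'(t)+g(F[t,x])+\eps_{i+1}\ell(F[t,x])\bigr\},
\]
where $t$ ranges over its terminals. This agrees with $\phi'$ on terminals, because the tree path between two of them is a concatenation of links of $G_{i+1}$.

We claim that every undeleted edge $e=uv$ of $B$ satisfies
\begin{equation}\label{eq:edge}
|\err_{\phi_F}(e)|\le7\lambda\eps_{i+1}\ell_F(e).
\end{equation}
Summing \eqref{eq:edge} along $P$ then proves the lemma. If $e$ is released, \eqref{eq:edge} is immediate. Otherwise $u$ and $v$ lie in intact pieces. If they lie in the same piece, the cycle formed by $e$ and $F[v,u]$ lies in an intact cell. Its gradient is at most $\eps_d\ell_F(e)$ in absolute value, so $|\err_{\phi_F}(e)|\le2\eps_{i+1}\ell_F(e)$.

Now let $e$ be crossing, and let $e_1,\dots,e_p$ be the walk that spans it in the ranked spanner of its bucket. If step $a$ has rank $j$, then $\hat e_a$ consists of links with pins of height $i+1+j$, so $|\err_{\phi'}(\hat e_a)|\le\eps_{i+1+j}2^s$. The walk $\hat e$ followed by the reverse of $\hat e_1\cdots\hat e_p$ is closed. By Lemma~\ref{lem:buckets},
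\[
|\err_{\phi'}(\hat e)|\le2^s\Bigl(\frac{p+1}{k}+\sum_{j}\lambda^{j+1}\eps_{i+1+j}\Bigr)\le3\lambda\eps_{i+1}2^s .
\]
Here we used $(p+1)/\eps_d\le\Gamma\le k$ and $\Lambda\ge2\lambda$. The ends of $\hat e$ are terminals, so $\hat e$ has the same error under $\phi_F$. Its two tree paths contribute at most $\eps_{i+1}\ell_F(e)$, and $2^s\le2\ell_F(e)$. This proves \eqref{eq:edge}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}, item~\ref{L:pot}]
Set $\phi=\phi'$ on terminals and on vertices outside $B$. All copies are terminals, so this is consistent on split vertices. Every released link, and so every link with a pin of height $>i$, has the same error under $\phi$ and $\phi'$. A component of $B$ without terminals is small and forms an intact cell, and there we use its stored potential. It remains to define $\phi$ on the other components, and to bound the error of their undeleted edges.

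\emph{A coarse extension.} Let $\rho(x)$ be the distance from $x$ to the terminals. Since all of $A$ are terminals, there is a nearest terminal $t_x$ in $\Ball(x)$. If $x$ is not a terminal, then $\Ball(x)$ is intact. So $\pi(x,t_x)$ never has a deleted edge. Put $\psi(x)=\phi'(t_x)-g(\pi(x,t_x))$. Let $P$ be a short path from $x$ to $y$ without deleted edges. Applying Lemma~\ref{lem:terminal} to the walk $t_x\to x\to y\to t_y$ gives
\begin{equation}\label{eq:coarse}
|\err_\psi(P)|\le L\bigl(\ell(P)+\rho(x)+\rho(y)\bigr).
\end{equation}

\emph{Local potentials.} Call a cluster $X$ \emph{usable} if $2r_X<\rho(c_X)$. Such a cluster has no terminal and lies in the intact cell $\Ball(c_X)$. Every $x\in X$ satisfies $\dist(c_X,x)\le\rho(x)$ and $\rho(c_X)\le2\rho(x)$. Let $\chi_X$ be the potential of that cell, shifted so that $\chi_X(c_X)=\psi(c_X)$. Comparing the errors of $\pi(c_X,x)$ under $\chi_X$ and $\psi$, and using \eqref{eq:coarse}, we get
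\begin{equation}\label{eq:local}
|\chi_X(x)-\psi(x)|\le5L\rho(x)\qquad\text{for all }x\in X.
\end{equation}

\emph{The extension.} Let $b_X(x)=\dist(x,V(B)\setminus X)$, which is at most $\rho(x)$ for usable $X$. With $\beta=160\kappa L$, define for every non-terminal $x$
\[
\phi(x)=\min\bigl\{\chi_X(x)-\beta\,b_X(x)\;:\;X\text{ usable},\ x\in X\bigr\}.
\]
Choose a scale $s$ with $\rho(x)/(8\kappa)<s\le\rho(x)/(4\kappa)$. A cluster of this scale containing the ball of radius $s$ around $x$ is usable, and it has $b_X(x)\ge s$. So the minimum exists, and by \eqref{eq:local} it is at most $\psi(x)-15L\rho(x)$. Using \eqref{eq:local} again, the minimizing cluster $X$ satisfies
\begin{equation}\label{eq:deep}
b_X(x)\ge\rho(x)/(16\kappa),\qquad\text{and}\qquad|\phi(x)-\psi(x)|\le2\beta\rho(x).
\end{equation}
The second bound also holds for terminals.

Consider an undeleted edge $e$ traversed from $u$ to $v$. If $u$ is not a terminal and its minimizing cluster $X$ contains $v$, then
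\[
\phi(v)\le\chi_X(v)-\beta b_X(v)\le\phi(u)+g(e)+(\eps_d+\beta)\ell(e).
\]
Otherwise $\rho(u)\le16\kappa\ell(e)$ by \eqref{eq:deep}, so $\rho(v)\le17\kappa\ell(e)$. Then \eqref{eq:coarse} and \eqref{eq:deep} give $|\err_\phi(e)|=O(\kappa^2L)\ell(e)$. Applying this to both directions of $e$ shows $|\err_\phi(e)|\le\Ot(1)\eps_{i+1}\ell(e)$ in all cases. We choose $\Lambda$ to be at least this factor, and then $\phi$ is $i$-valid.

To evaluate $\phi(x)$ we inspect the $\Ot(1)$ clusters containing $x$. Testing usability requires a scan of one ball. A usable cluster has at most $\Delta$ vertices, and needs only the value $\phi'(t_{c_X})$.
\end{proof}

\section{Ranked Spanners}\label{sec:spanner}

We now prove Theorem~\ref{thm:spanner}. We connect all vertices by short paths to a core that is smaller by a factor $k$, and handle the core recursively, as in \cite{CS21,Chu21}. The edges of the core come from the cut-matching game of \cite{KKOV07}, with a recursive cut player as in \cite{CGL20}. We play the game lazily: a matching is added only when the recursive call fails.

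\subsection{Two Counting Lemmas}

The first lemma is the entropy argument of \cite{KKOV07}.

\begin{lemma}[Few matchings]\label{lem:entropy}
Let $M_1,\dots,M_q$ be matchings on a set $T$ of $t\ge2$ vertices, each with at least $t/10$ edges. Suppose that for each $a$ some cut is crossed by all edges of $M_a$ and by at most $t/100$ edges of the earlier matchings. Then $q=O(\log t)$.
\end{lemma}
\begin{proof}
Each vertex $v$ holds a distribution $p_v$ on $T$, initially the point mass at $v$. Process the matchings in order; an edge $uv$ replaces both $p_u$ and $p_v$ by their average. The total entropy never decreases and is at most $t\log t$.

Fix $a$ and its cut, and sum over $v$ the mass that $p_v$ puts on the side not containing $v$. A crossing edge raises this sum by at most $1$, and other edges preserve it. So just before $M_a$, at most $t/25$ vertices have more than a quarter of their mass on the other side. At least $t/20$ edges of $M_a$ therefore average distributions at total variation distance at least $1/2$. By Pinsker's inequality each of them adds $\Omega(1)$ entropy.
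\end{proof}

The second lemma bounds the number of parent changes in an Even--Shiloach tree in terms of vertices rather than edges. A randomized rule for a similar assignment problem appears in \cite{BSS22}.

\begin{lemma}[Least-loaded assignment]\label{lem:jobs}
There are $J$ jobs and $M$ machines, and machines fail permanently over time. From its first assignment on, each job has a shrinking set of permitted machines, none of which has failed. A job is reassigned only after its machine fails. It always goes to a permitted machine that has received the fewest assignments so far. Then there are $O((J+M)\log^4(J+M))$ assignments.
\end{lemma}
\begin{proof}
Number the assignments $1,\dots,N$, where $N\le JM$, and let $L=1+\lceil\log_{3/2}N\rceil$. Let $N_y$ be the total number of assignments to machine $y$. If assignment $s$ is the $a$-th one to $y$, its \emph{height} is $a$. Let $\delta(s)=1+s_y-s$, where $s_y$ is the last assignment to $y$. The \emph{class} of $s$ is $(y,\lfloor\log_{3/2}\delta(s)\rfloor)$. Call $s$ \emph{early} if it is among the first $\lceil N_y/(2L^2)\rceil$ of its class. At most $N/(2L)+ML$ assignments are early.

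Let $s<s'$ be consecutive assignments of one job, where $s'$ goes to $y$. The machine of $s$ failed before $s'$, so $\delta(s)\le s'-s$. Since $y$ was permitted at time $s$,
\begin{equation}\label{eq:height}
\mathrm{height}(s')\ge\mathrm{height}(s)+\#\{\text{assignments to $y$ strictly between $s$ and $s'$}\}.
\end{equation}
Call $s'$ \emph{slow} if $\delta(s')\le2\delta(s)$. As $\delta$ cannot double $L$ times in a row, $N\le L(J+\#\text{slow})$.

Suppose $s'$ is slow and not early. Every $s''<s'$ in its class has $s'-s''=\delta(s'')-\delta(s')<\delta(s')/2\le s'-s$. So the count in \eqref{eq:height} is at least $N_y/(2L^2)$. Since $N_y\ge\mathrm{height}(s)$, the height of the job grows by a factor $1+1/(2L^2)$. Its height never decreases, so this happens $O(L^3)$ times per job. Thus $N\le O(JL^4)+N/2+ML^2$.
\end{proof}

\subsection{Maintaining One Large Cluster}

Let $R=\Theta(\log m)$ exceed the bound of Lemma~\ref{lem:entropy}, and set
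\[
\sigma=\frac1{200R},\qquad h=\Theta(\sigma^{-1}\log m),\qquad\tau=\Bigl\lceil\frac{100(h+1)}{\sigma}\Bigr\rceil,\qquad\eta=\frac{\sigma}{3\tau R}.
\]
Let $N(S)$ denote the set of neighbors of $S$ outside $S$. To \emph{grow} a nonempty set $S$, add $N(S)$ to it until $|N(S)|\le\sigma|S|/2$. This takes time $O(D|S|)$ for the final $S$. We choose $h$ so that it takes fewer than $h/2$ steps. Hence two sets at distance more than $h$ grow into disjoint sets, one of which has at most half of the vertices.

\paragraph{Algorithm.}
The procedure $\textsc{Cluster}(H)$, for $H$ with $n\ge2$ vertices, maintains a set $X$, initially $V(H)$. A vertex leaves $X$ when it is deleted, or when the procedure \emph{carves} a set $S$ containing it. Every carved set satisfies
\begin{equation}\label{eq:carve}
|S|\le|X|/2\qquad\text{and}\qquad|N_{H[X]}(S)|\le\sigma|S|.
\end{equation}
The procedure \emph{halts} as soon as $|X|\le3n/4$. At that moment $|X|\ge n/4$.

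Let $t=\max\{1,\lfloor n/k\rfloor\}$. Time is divided into \emph{epochs}, and an epoch ends as soon as at least $\eta t$ vertices have left $X$ during it. An epoch starts by choosing any $T\subseteq X$ of size $t$, and an empty graph $W$ on $T$. We will add matchings to $W$. Each edge of $W$ comes with a path in $H$ of at most $h$ edges, and each vertex lies on at most $\tau$ paths per matching. A vertex of $T$ is \emph{dead} if it has left $X$, or if the path of one of its edges in $W$ contains a vertex that has left $X$.

An epoch consists of \emph{rounds}. A round starts a new recursive call $\textsc{Cluster}(W)$, whose maintained set we denote by $Z$. If $t=1$, there is a single round with $Z=T$ and no recursive call. Initially and after each deletion, we apply the first applicable rule until none applies.
\begin{enumerate}
\item If the recursive call has halted, perform the matching step below.
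\item If $Z$ contains a dead vertex, delete that vertex in the recursive call.
\item If some $v\in X$ has distance more than $h$ from $Z$ in $H[X]$, grow $\{v\}$ in $H[X]$. Carve the result if it has at most $|X|/2$ vertices. Otherwise grow $Z$ and carve the result; this ends the epoch, since $|Z|>3t/4$.
\end{enumerate}
Distances from $Z$ are maintained with one Even--Shiloach tree per round.

When no rule applies, each vertex of $X$ at distance $l\ge1$ from $Z$ has a \emph{parent}, a neighbor in $X$ at distance $l-1$. It keeps this parent while both remain in $X$ at the same distances. When it needs a new parent, it picks a neighbor at distance $l-1$ that has been picked least often in this round while at that distance.

\paragraph{The matching step.}
Both $Z\cap X$ and $(T\setminus Z)\cap X$ have at least $t/4-\eta t\ge t/5$ vertices. Greedily match vertices of the first set to vertices of the second along paths in $H[X]$ with at most $h$ edges. New paths must avoid \emph{full} vertices, those already on $\tau$ paths of this step. This needs one more Even--Shiloach tree, and at most $t(h+1)/\tau\le\sigma t/100$ vertices become full.

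If at least $t/10$ pairs are matched, add the matching to $W$ and start a new round. Otherwise each side has at least $t/20$ vertices that are neither matched nor full. These two sets are at distance more than $h$ in $H[X]$ without the full vertices. Grow both in that graph and carve the smaller result $S$. It has at most $\sigma|S|/2+\sigma t/100\le\sigma|S|$ neighbors in $H[X]$, so \eqref{eq:carve} holds. As $|S|\ge t/20$, the epoch ends.

\begin{claim}\label{clm:rounds}
An epoch has at most $R$ rounds.
\end{claim}
\begin{proof}
Suppose $W$ consists of fewer than $R$ matchings when the recursive call halts. Fewer than $\eta t$ vertices have left $X$ in this epoch, so at most $(2\tau R+1)\eta t\le\sigma t$ vertices are dead. An edge of $W$ between $Z$ and $T\setminus Z$ has an endpoint that is dead, or that was a neighbor of a set carved by the recursive call. By \eqref{eq:carve} there are at most $\sigma t$ such neighbors. So at most $2R\sigma t=t/100$ edges cross the cut. The next matching therefore satisfies the hypothesis of Lemma~\ref{lem:entropy}, and the number of matchings stays below $R$.
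\end{proof}

Let $S_0$ be the set of parent edges. Let $S_{j+1}$ be the union of the paths of the edges in the set $S_j$ of the current recursive call.

\begin{lemma}\label{lem:cluster}
Until $\textsc{Cluster}(H)$ halts, any two vertices of $X$ are joined by a walk in $H[X]$ with at most $2h^{j+1}$ steps of rank $j$, all in $S_j$, for each $j$. The sets $S_j$ lie in $H[X]$, and they satisfy the bounds on size, insertions and time in Theorem~\ref{thm:spanner}.
\end{lemma}
\begin{proof}
When no rule applies, $Z$ has no dead vertex, so the paths of all edges of $W[Z]$ lie in $H[X]$. Follow at most $h$ parent edges from each of the two vertices to $Z$. Join the ends by the walk of the recursive call, with each edge replaced by its path. The first statement follows by induction.

A call at recursion depth $j$ has at most $n/k^j$ vertices. So $j\le r$ and $|S_j|\le h^jn/k^j$.

A call on $n'$ vertices, with core size $t'$, has at most $n'/(\eta t')+1=\Ot(k)$ epochs. By Claim~\ref{clm:rounds} it has $\Ot(k)$ rounds, and its recursive calls have at most $R(n'/\eta+t')=\Ot(n')$ vertices in total. Hence all calls at depth $j$ together have $\Ot(1)^jn$ vertices.

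Within a round, distances from $Z$ only increase. Apply Lemma~\ref{lem:jobs} with a job $(v,l)$ and a machine $(v,l)$ for each vertex $v$ and each $l\le h$. The machine fails when $v$ leaves $X$ or its distance exceeds $l$. While $v$ is at distance $l$, all its neighbors are at distance at least $l-1$, so its set of possible parents only shrinks. Thus a round makes $\Ot(n')$ parent choices.

Each parent choice at depth $j$ inserts at most $h^j$ edges into $S_j$, which we maintain with reference counts. This gives $k\,\Ot(1)^{j+1}n$ insertions. Apart from this and its recursive call, a round takes time $\Ot(Dn')$ by Theorem~\ref{thm:es}. Here each growing step is paid for by the carved set or by the end of the epoch. Recursive calls have degree at most $R$, and the time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Start an \emph{instance} of $\textsc{Cluster}$ on $H$. When an instance on a graph $H'$ carves a set $S$, start a new instance on the edges of $H'[X]$ that have an endpoint in $S$. When it halts, start a new instance on the remaining graph $H'[X]$. We skip graphs without edges, and we do none of this inside recursive calls. A deletion is passed to all running instances containing the vertex, and $S_j$ is the union of their sets $S_j$.

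Every edge of $H$ lies in $H'[X]$ for some running instance, so Lemma~\ref{lem:cluster} provides its walk. By \eqref{eq:carve}, the instances started by an instance on $n'$ vertices have at most $3n'/4$ vertices each, and at most $(1+\sigma)n'$ in total. So there are $O(\log m)$ generations, each with $(1+\sigma)^{O(\log m)}n=O(n)$ vertices. Summing Lemma~\ref{lem:cluster} over all instances proves the theorem.
\end{proof}

\section{Minimum Cost Flow IPM}\label{sec:ipm}

We finish with a version of the IPM of \cite{CKL22,BLS23} that fits the interface of Theorem~\ref{thm:ds}. We continue the logarithmic barrier linearly below a threshold $\delta\le1$, as is done for dual variables in \cite{LW26,CLMW26}:
\[
b(x)=\begin{cases}-\ln x&x\ge\delta,\\-\ln\delta+1-x/\delta&x<\delta,\end{cases}
\qquad w(x)=-b'(x)=\frac1{\max\{x,\delta\}} .
\]
Since $1/w$ is $1$-Lipschitz, $w(x)|y-x|\le s\le\frac12$ implies $|w(y)-w(x)|\le2sw(x)$.

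\subsection{Descent via Min-Ratio Cycles}

Consider an objective $\sum_eh_e(f_e)$ with derivatives $g_e=h_e'$ and length functions $\ell_e>0$, where $|g_e|$, $\ell_e$ and $1/\ell_e$ are at most $m^{O(1)}$. Call it \emph{stable} if $\ell_e(x)|y-x|\le s\le\frac12$ implies that $g_e$ and $\ell_e$ each change by at most $2s\ell_e(x)$ from $x$ to $y$.

We store the graph in the data structure of Theorem~\ref{thm:ds}. An edge is inserted with its current flow $\bar f_e$, and with gradient $g_e(\bar f_e)$ and length $\ell_e(\bar f_e)$, both rounded with error at most $k^{-3}\ell_e(\bar f_e)$. To \emph{refresh} an edge, we delete it and insert it again. The procedure $\textsc{Descend}$ repeats the following step. If some edge has $\ell(e)|x_e-\bar f_e|\ge k^{-2}$, refresh it. Otherwise, push if the state is active and stop if it is settled.

\begin{lemma}[Descent]\label{lem:descent}
For a stable objective, every push decreases the objective by at least $k^{-4}/4$, and $\textsc{Descend}$ makes no more refreshes than pushes overall. When it stops, the potential $\phi$ satisfies
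\[
|g_e(f_e)-(\phi(v)-\phi(u))|\le\ell_e(f_e)/4\qquad\text{for all }e=(u,v).
\]
\end{lemma}
\begin{proof}
Before a push we have $\ell(e)|f_e-\bar f_e|\le2k^{-2}$, so $\ell(e)|f_e-\bar f_e|\le3k^{-2}$ at all times. By stability, the true gradient and length of $e$ are within $7k^{-2}\ell(e)$ of the stored ones. A push thus gains at least $\alpha\ell(P)(k^{-1}-7k^{-2})\ge k^{-4}/4$. Likewise, a $\frac18$-potential for the stored values is a $\frac14$-potential for the true ones. Each refresh uses up variation $k^{-2}$ of the values $\ell(e)x_e$, and each push supplies at most $k^{-3}$.
\end{proof}

\subsection{Algorithm}

Let $U$ and $C\ge1$ bound the capacities and absolute costs. We may assume $|F|\le mCU$. Join each vertex of nonzero demand to a new vertex by an edge of cost $3mCU$, with direction and capacity chosen so that saturating these edges routes the demands. An integral flow that uses one of them costs more than $F$, so the answer does not change. Redefine $m$, $U$ and $C$ for the enlarged graph, and let $K=mCU$ and $\delta=K^{-5}$.

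The flow $f$ initially saturates the new edges, and every other edge arrives with flow $0$. It always routes the demands, but it may violate the capacity constraints. For a parameter $\mu$, initially $K$, we use
\[
\Psi(f)=\frac{c^\top f-F}{\mu}+\sum_e\bigl(b(f_e)+b(u_e-f_e)\bigr),\qquad\ell_e(x)=w(x)+w(u_e-x).
\]
This objective is stable, and $1/U\le\ell_e\le2/\delta$.

After each insertion we run $\textsc{Descend}$, and answer ``no'' when it stops. We track $c^\top f$ and interrupt whenever $c^\top f-F\le3m\mu$. If $\mu>1/(10m)$ at that point, we halve $\mu$, refresh all edges and continue. Otherwise we terminate, round $f$ as described below, and output the result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Running time.} Let $\nu(f)=\sum_e\max\{0,-f_e,f_e-u_e\}$ be the total violation. For $z\ge0$ we have $b(-z)\ge z/\delta$ and $b(u_e+z)\ge-\ln U-z$. Also $b\ge-\ln U$ on $[0,U]$. Therefore
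\begin{equation}\label{eq:lower}
\Psi(f)\ge\frac{c^\top f-F}{\mu}+\frac{\nu(f)}{2\delta}-2m\ln U .
\end{equation}
Initially $\Psi=O(m\log m)$. An insertion adds $O(\log m)$, and each of the $O(\log m)$ halvings adds at most $3m$. So the initial value and all increases sum to $O(m\log m)$. Before every push $c^\top f>F$, so $\Psi\ge-2m\ln U$. By Lemma~\ref{lem:descent} there are $\Ot(mk^4)$ operations in total, and they take time $mk^{O(1)}$.

\emph{Negative answers.} Suppose $\textsc{Descend}$ stops. For $e=(u,v)$, Lemma~\ref{lem:descent} gives $|\xi_e|\le1/4$ with
\[
\bar c_e:=c_e/\mu-(\phi(v)-\phi(u))=(1+\xi_e)w(f_e)-(1-\xi_e)w(u_e-f_e).
\]
Let $f^*$ be any feasible flow. Then $f-f^*$ is a circulation and $0\le f^*_e\le u_e$. Using $xw(x)\le1$,
\[
\frac{c^\top(f-f^*)}{\mu}=\sum_e\bar c_e(f_e-f_e^*)\le\sum_e\Bigl((1+\xi_e)w(f_e)f_e+(1-\xi_e)w(u_e-f_e)(u_e-f_e)\Bigr)\le2m .
\]
Since $c^\top f>F+3m\mu$, we get $c^\top f^*>F$.

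\emph{Termination.} At termination $\mu\ge1/(20m)$ and $c^\top f\le F+3/10$. Every flow satisfies $c^\top f\ge-K-C\nu(f)$. So \eqref{eq:lower} gives $\nu(f)/(2\delta)\le O(m\log m)+20m(2K+C\nu(f))$, and hence $\nu(f)=O(K^{-3})$. The penalized cost $c^\top f+4K\nu(f)$ is therefore at most $F+\frac12$.

On each edge the penalized cost is linear between consecutive integers. Theorem~\ref{thm:round} thus yields an integral flow $f'$ that routes the demands and has penalized cost at most $F+\frac12$. If $\nu(f')\ge1$, its penalized cost would be at least $2K>F+\frac12$. So $f'$ is feasible and $c^\top f'\le F$.
\end{proof}

\subsection{Strongly Connected Components and Topological Order}

As in \cite{CKL24}, an edge that carries much flow must lie in an SCC, and we simulate its contraction with a very short edge. The order comes from the potential.

\begin{proof}[Proof of Theorem~\ref{thm:scc}]
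Ignore loops and let $\delta=1$. We maintain a circulation $f$. An edge arrives as an \emph{ordinary} edge, with flow $0$, $h_e=b$ and $\ell_e=w$. If a refresh finds $f_e\ge m^2$, the edge becomes \emph{frozen}: from then on $h_e=0$ and $\ell_e=m^{-4}$. We run $\textsc{Descend}$ after each insertion. We maintain the connected components of the frozen edges, ignoring directions, by relabeling the smaller side at each merge. Each component has a representative vertex.

\emph{Running time.} An ordinary edge has $\bar f_e<m^2$, and hence $f_e\le2m^2$ at all times. Let $\nu$ be the total negative flow on ordinary edges, in absolute value. The objective is at least $\nu-m\ln(2m^2)$. An insertion raises it by $1$, and freezing an edge raises it by at most $\ln(2m^2)$. So there are $\Ot(mk^4)$ pushes, and $\nu=O(m\log m)<m^2$ throughout.

\emph{Frozen edges lie in SCCs.} We use induction over time. Suppose $e=(u,v)$ is about to be frozen, and $u$ is not in the set $S$ of vertices reachable from $v$. No edge leaves $S$, and by induction no frozen edge enters it. So the flows on the ordinary edges entering $S$ sum to zero. This gives $f_e\le\nu<m^2$, a contradiction.

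\emph{The order.} When $\textsc{Descend}$ stops, Lemma~\ref{lem:descent} shows that every ordinary edge $e=(u,v)$ has
\[
\phi(u)-\phi(v)\ge\tfrac34w(f_e)\ge\tfrac38m^{-2}.
\]
It also shows that $\phi$ varies by at most $m^{-3}$ within a component of frozen edges. Label each component by $-\phi$ at its representative, breaking ties by vertex index. Then the labels strictly increase along every ordinary edge. Hence no directed cycle contains an ordinary edge, the components are exactly the SCCs, and the labels order them topologically. Computing a label takes one evaluation of $\phi$.
\end{proof}

\end{document}
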